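# Prime torsion in Tate–Shafarevich groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Tate–Shafarevich group of an elliptic curve records the failure of a local-to-global principle for equations of genus one. Pariah moonshine supplies congruences that test whether a prime divides its order for certain quadratic twists, but does not say whether the test is passed infinitely often. The known infinite families with odd torsion rest on rational isogenies. Here we give a construction that needs no isogeny and no bound on ranks. We prove that every elliptic curve over $\mathbb Q$ has infinitely many quadratic twists whose Tate–Shafarevich group has an element of order 3, and infinitely many with an element of order 5. We also produce infinite families with elements of order 11 and of order 17, which appear to be the first.

## Introduction

A curve of genus one may have points over the real numbers and over every $p$-adic field, and yet have no rational point. The Tate–Shafarevich group $\text{Ш}(E)$ collects the curves of this kind whose Jacobian is a given elliptic curve $E$. Heuristics [4] predict that every prime divides its order for a positive proportion of elliptic curves. It is not known that every prime does so even once.

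Duncan, Mertens and Ono [1,2] found that the O'Nan group has something to say about this. For the quadratic twists of a curve of conductor 15, they showed that a congruence between class numbers and traces of O'Nan symmetries decides whether the 5-Selmer group vanishes. They gave similar criteria for the primes 7, 11 and 19. Such a criterion treats one twist at a time. Modular forms can often show that a prime fails to divide infinitely often [3], but they have not shown that it divides infinitely often.

The $p$-part of $\text{Ш}$ is known to be unbounded for $p=2,3,5,7,13$, by work of Cassels, Bölling, Fisher and Matsuno [5–8]. For odd $p$ the proofs use families of curves with a rational $p$-isogeny. For the twists of a fixed curve, Balog–Ono [9] treated certain curves with a rational point of order 3, 5 or 7, and Bhargava–Klagsbrun–Lemke Oliver–Shnidman [10] treated certain curves with 3-isogenies. We know of no infinite family for $p=11$ or $p>13$.

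Without an isogeny, the available tool is the visibility method of Cremona–Mazur [11], recently applied to twists by Shiga [12]. If $E$ and $B$ have isomorphic $p$-torsion, then rational points of a twist of $B$ can give Selmer classes for the same twist of $E$. One must then show that these classes do not come from points of that twist of $E$. This is usually done by computing its rank, and that is the obstacle to infinite families. The relevant twists form a set of density zero, to which Smith's theorem on ranks [13] does not apply.

We avoid ranks altogether. Along a family of twists found by Mestre [14], we express the Cassels–Tate pairing of two such classes as a finite sum of local terms. We then find a prime at which the local term is not constant.

## Results

The main results are Theorems 1 and 2. Both follow from a criterion that is valid for every odd prime (Theorem 4). Theorem 3 is a statement about density, and has a separate proof.

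### Twists.

Let $p$ be an odd prime. If $A$ is the curve $y^2=f(x)$, write $A^D$ for the twist $Dy^2=f(x)$. For a prime $v$, let $\mathcal L_v(A)\subset H^1(\mathbb Q_v,A[p])$ be the image of the Kummer map on $A(\mathbb Q_v)$. It is its own orthogonal complement for the Tate pairing. The Selmer groups fit into exact sequences
$$0\to A(\mathbb Q)/nA(\mathbb Q)\to \mathrm{Sel}_n(A)\to \text{Ш}(A)[n]\to 0 .$$
The real place contributes nothing to cohomology, since $p$ is odd.

**Theorem 1.** *Let $E$ be any elliptic curve over $\mathbb Q$, and let $p$ be 3 or 5. There are infinitely many fundamental discriminants $D$ for which $\text{Ш}(E^D)$ has an element of order $p$.*

*If $p=5$ and $E$ is $y^2=x^3-12987x-263466$, then infinitely many such $D$ are negative, congruent to 1 modulo 3, and not squares modulo 5.*

The second statement concerns exactly the family in Theorem 4 of [1]. So the O'Nan congruence found there holds infinitely often on account of the Tate–Shafarevich group.

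**Theorem 2.** *There are infinitely many fundamental discriminants $D$ for which $\text{Ш}(E^D)$ has an element of order $p$, in each of the following cases.*
$$p=11,\qquad E:\ y^2+xy+y=x^3-x^2+117885809240\,x+16240157710556505 .$$
$$p=17,\qquad E:\ y^2+xy=x^3-8x+27 .$$

Together with [5–8], this shows that every prime $p\le 17$ is the order of an element of $\text{Ш}$ for infinitely many elliptic curves over $\mathbb Q$.

**Theorem 3.** *Let $E$ be any elliptic curve over $\mathbb Q$, and let $p$ be 3 or 5. There is an elliptic curve $E'$ over $\mathbb Q$ with $E'[p]\cong E[p]$ such that the fundamental discriminants $D$ with $\text{Ш}(E'^D)[p]\ne0$ have positive upper density.*

### Congruences.

Let $E$ and $B$ be elliptic curves over $\mathbb Q$, with a fixed isomorphism of Galois modules $E[p]=B[p]=V$. Then $E^D[p]=B^D[p]$ as well. The following comparisons are standard.

**Lemma 1.** *Let $D\in\mathbb Q_v^\times$. Then $\mathcal L_v(E^D)=\mathcal L_v(B^D)$ in each of these cases.*

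1. *$v\ne p$, and either $E$ and $B$ both have good reduction, or $E^D$ and $B^D$ both have Tamagawa number prime to $p$.*
2. *$v=p\ge5$, and $E$ and $B$ both have good reduction.*
3. *$v=p$, and $E$ and $B$ both have multiplicative reduction, with minimal discriminants of valuation prime to $p$.*

*Proof.* Membership in $\mathcal L_v$ can be tested over an extension of degree prime to $p$, so we may adjoin square roots when convenient. In case 1, both groups consist of the unramified classes [15]. In case 2, over $\mathbb Q_p(\sqrt D)$ both are the flat cohomology of a finite flat model of $V$. This model is unique, because the ramification index is less than $p-1$ [16]. In case 3, we may assume that both are Tate curves. Each group is then the image of $H^1(\mu_p)$, and $\mu_p$ is the only Galois-stable line in $V$. ∎

Write $B$ as $y^2=f(x)=x^3+ax+b$, and assume $ab\neq0$. Following Mestre [14], put
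$$x(u)=-\frac ba\cdot\frac{u^4+u^2+1}{u^2(u^2+1)} .$$
Then $f(u^2x(u))=u^6f(x(u))$. Up to a square, $f(x(u))$ equals
$$F(u)=-ab\,(u^2+1)\left(b^2(u^4+u^2+1)^3+a^3u^4(u^2+1)^2\right).$$
This polynomial has 14 distinct roots. Indeed, the finite critical values of $(s^2+s+1)^3/(s^2+s)^2$ are $0$ and $27/4$, and $-a^3/b^2$ is neither. So the smooth projective curve $C$ defined by $y^2=f(x(u))$ has genus 6. It has two maps to $B$,
$$\phi_1(u,y)=(u^2x(u),\,u^3y),\qquad \phi_2(u,y)=(x(u),\,y).$$
Both change sign under the hyperelliptic involution. Hence each $u$ with $D=F(u)\ne0$ gives two points $P_1(u),P_2(u)$ on $B^D$. At $u=0$, the point $P_2$ is the origin and $P_1$ has $x$-coordinate $-b/a$.

Call $u\in\mathbb Q_v$ *admissible* if $D=F(u)\ne0$ and the Kummer classes of $P_1(u)$ and $P_2(u)$ lie in $\mathcal L_v(E^D)$. This holds whenever Lemma 1 applies to $D$. One more case will be needed.

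**Lemma 2.** *If $v\nmid 6p$, and $E$ has good reduction and $B$ has multiplicative reduction at $v$, then $0\in\mathbb Q_v$ is admissible.*

*Proof.* Rescale so that $a$ and $b$ are units at $v$. Then $D=F(0)=-ab^3$ is a unit, so $\mathcal L_v(E^D)$ is the unramified subgroup. Since $f(-b/a)=-(b/a)^3$ is a unit, $P_1(0)$ has nonsingular reduction. Its Kummer class is therefore unramified. ∎

Extend the identification of $E[p]$ with $B[p]$ to an identification of the abelian groups $E[p^2]$ and $B[p^2]$. Write $gm$ for the Galois action on $B[p^2]$, and $g*m$ for the action on $E[p^2]$. Then
$$g*m=gm+\xi(g)\,g(pm)$$
for a cocycle $\xi$ with values in $\mathrm{End}(V)$. The two actions have the same determinant, so $\xi$ takes values in the trace-zero part $\mathrm{End}^0(V)$.

Suppose that $\ell\equiv1\pmod 4$ is a prime other than $p$, that $a$ is a unit at $\ell$, and that $\ell$ divides $b$. Fix $i=\sqrt{-1}\in\mathbb Z_\ell$. The reduction of $B$ has the automorphism $\iota(x,y)=(-x,-iy)$. It acts on $V$ with trace zero, and commutes with the Frobenius element $\mathrm{Fr}_\ell$.

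**Theorem 4.** *Suppose that the following conditions hold.*

1. *For every prime $v$ there is an admissible $u_v\in\mathbb Q_v$.*
2. *There is a prime $\ell$ as above at which $E$ has good reduction, such that $e=\mathrm{ord}_\ell(b)$ is prime to $p$ and $\mathrm{tr}(\xi(\mathrm{Fr}_\ell)\,\iota)\ne0$.*

*Then for infinitely many fundamental discriminants $D$, the group $\text{Ш}(E^D)$ has an element of order $p$ that is not divisible by $p$. We may also require that $D/F(u_v)$ is a square at finitely many given places $v\ne\ell$, where $u_\infty$ is any real number with $F(u_\infty)\ne0$.*

The trace condition follows from
$$a_\ell(E)\not\equiv a_\ell(B)\pmod{p^2},\tag{1}$$
where $a_\ell$ is the trace of Frobenius. To see this, write the Frobenius endomorphism of the reduction of $B$ as $m+n\iota$ with $m,n\in\mathbb Z$. Then $a_\ell(E)-a_\ell(B)\equiv pn\,\mathrm{tr}(\xi(\mathrm{Fr}_\ell)\iota)\pmod{p^2}$.

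The next two subsections prove Theorem 4.

### Reciprocity.

The cochains used here are those of the Cassels–Tate pairing, in the form given by Flach [17] and Morgan–Smith [18]. We choose them once for the whole family.

Let $\Pi$ be the Galois group over $\mathbb Q(u)$ of the maximal everywhere unramified extension of $\overline{\mathbb Q}(C)$. It contains $\pi_1(C)$ with index 2. Let $\chi$ be the corresponding quadratic character. Each $u$ in a field $k\supset\mathbb Q$ with $F(u)\neq0$ gives a specialization map $G_k\to\Pi$, defined up to conjugacy. Under it, $\chi$ becomes the character of $k(\sqrt{F(u)})$.

The division points of $\phi_1$ and $\phi_2$ generate unramified covers of $C$. So we have Kummer cocycles
$$\tilde s_1:\Pi\to B[p^2]\otimes\chi,\qquad s_1=p\tilde s_1:\Pi\to V\otimes\chi,\qquad s_2:\Pi\to V\otimes\chi,$$
which specialize to those of $P_1(u)$ and $P_2(u)$.

Put $W=\mathrm{Sym}^2V$, and let $\langle\ ,\ \rangle$ be the Weil pairing of $B$. The formula $(\xi,\,vv')\mapsto\langle\xi v,v'\rangle$ defines a perfect pairing $\mathrm{End}^0(V)\times W\to\mu_p$. We use it and the trace form to identify $W(-1)$ with $\mathrm{End}^0(V)$. The cup product $s_1\cup s_2$ is taken with values in $W$.

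We use the following standard consequence of Poincaré duality. Let $Z$ be a smooth projective curve over an algebraically closed field, with maps $\phi_1,\phi_2$ to an elliptic curve whose $p$-torsion is $V$. Then the cup product of their Kummer classes in $H^2(Z,W)=\mathrm{End}^0(V)$ is
$$\text{the trace-zero part of }\ \phi_{1*}\phi_2^*\ \text{ acting on }V,\tag{2}$$
up to a fixed nonzero constant.

**Lemma 3.** *There is a continuous cochain $\epsilon:\Pi\to W$ with $d\epsilon=s_1\cup s_2$.*

*Proof.* Let $\overline\Pi$ be the kernel of $\Pi\to G_{\mathbb Q}$. The hyperelliptic involution acts on $H^1(C_{\overline{\mathbb Q}},\mathbb F_p)$ as $-1$, so $H^1(\overline\Pi,W)=0$. The Hochschild–Serre spectral sequence gives an exact sequence
$$H^2(\mathbb Q,W)\to H^2(\Pi,W)\to H^2(C_{\overline{\mathbb Q}},W).$$
The endomorphism $\phi_{1*}\phi_2^*$ of $B$ is defined over $\mathbb Q$, so it is an integer. By (2), the class of $s_1\cup s_2$ comes from $H^2(\mathbb Q,W)$. Specialization at $u=0$ is a section of $\Pi\to G_{\mathbb Q}$, and $s_2$ is a coboundary along it. So the class is zero. ∎

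Fix such an $\epsilon$. In the semidirect product of $\Pi$ with $E[p^2]\otimes\chi$, consider the subgroup
$$\widetilde\Pi=\{(g,m): pm=s_1(g)\}.$$
On $\widetilde\Pi$, the cochain $t(g,m)=m-\tilde s_1(g)$ takes values in $V\otimes\chi$. Comparing the two Galois actions gives $dt=-\xi\cup s_1$. Therefore
$$z=t\cup s_2-\xi\cup\epsilon$$
is a 2-cocycle on $\widetilde\Pi$ with values in $\mu_p$.

Let $u\in\mathbb Q_v$ be admissible, and put $D=F(u)$. Some point of $E^D(\mathbb Q_v)$ has a Kummer cocycle $m$ with values in $E^D[p^2]$ such that $pm=s_1$. This cocycle lifts the specialization map to a homomorphism $G_{\mathbb Q_v}\to\widetilde\Pi$. Define $\Phi_v(u)\in\frac1p\mathbb Z/\mathbb Z$ to be the local invariant of the pullback of $z$.

**Lemma 4.**

1. *The admissible elements form an open subset of $\mathbb Q_v$, on which $\Phi_v$ is well defined and locally constant.*
2. *For all $v$ outside a finite set $S$, every $u\in\mathbb Q_v$ with $F(u)\ne0$ is admissible and has $\Phi_v(u)=0$.*
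3. *Let $u\in\mathbb Q$ be admissible at every prime, with $\sum_v\Phi_v(u)\ne0$. Then the Kummer class of $P_1(u)$ gives an element of $\text{Ш}(E^{F(u)})[p]$ that is not divisible by $p$. In particular it is nonzero.*

*Proof.* 1. Conjugation in $\widetilde\Pi$ does not change the pullback of the class of $z$. A different choice of $m$ changes $t$ by a cocycle whose class lies in $\mathcal L_v(E^D)$. Such a class is orthogonal to $s_2$, by admissibility. So $\Phi_v$ is well defined.

The character $\chi$, the two Galois actions, and the functions $\tilde s_1,s_2,\epsilon$ all factor through a finite quotient $\Pi'$ of $\Pi$. By Krasner's lemma, the conjugacy class of $G_{\mathbb Q_v}\to\Pi'$ is locally constant in $u$. This gives the remaining claims.

2. The quotient $\Pi'$ defines an étale cover of $C$. Choose $S$, containing $p$ and the bad primes of $E$ and $B$, so that this cover extends to an étale cover of a smooth proper model of $C$ over $\mathbb Z[1/S]$. For $v\notin S$, admissibility follows from Lemma 1.

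Put $L=\mathbb Q_v(\sqrt D)$. A point of $C(L)$ above $u$ extends to an integral point, so $G_L\to\Pi'$ is unramified. The cocycle $m$ is unramified over $L$ as well, because $E$ has good reduction. So over $L$ the pullback of $z$ is inflated from $\widehat{\mathbb Z}$, and its class is zero. As $[L:\mathbb Q_v]$ is prime to $p$, we get $\Phi_v(u)=0$.

3. The class lies in $\mathrm{Sel}_p(E^D)$. If its image in $\text{Ш}(E^D)$ were divisible by $p$, it would lift to $\mathrm{Sel}_{p^2}(E^D)$. A cocycle representing the lift would define a homomorphism $G_{\mathbb Q}\to\widetilde\Pi$ whose local restrictions are of the kind used to define $\Phi_v(u)$. The pullback of $z$ would be a Brauer class of $\mathbb Q$ whose local invariants have nonzero sum. This contradicts the reciprocity law. ∎

### Degeneration.

It remains to make one local term vary. We do this by reading the ramification of $\epsilon$ from the special fibre of $C$. Flach [19] computed the ramification of classes with coefficients in a symmetric square in a similar way, using modular curves.

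**Lemma 5.** *Under condition 2 of Theorem 4, we have $\Phi_\ell(u)\ne\Phi_\ell(1)$ for all $u\in\mathbb Q_\ell$ close to $i$ and different from $i$.*

*Proof.* Both curves have good reduction at $\ell$, and $F(1)=-2ab(4a^3+27b^2)\ne0$. So these values are admissible. Let $L$ be the biquadratic extension of $\mathbb Q_\ell$, let $I$ be its inertia group, and let $R$ be the ring of integers of its maximal unramified extension. Every element of $\mathbb Q_\ell$ is a square in $L$. Hence each admissible $u$ lifts to a point of $C(L)$.

*Step 1: the local term.* Pull everything back to $G_L$ along such a point. The functions $\xi$, $s_1$, $s_2$ and $t$ are unramified. Choose an unramified cochain $\epsilon_0$ with $d\epsilon_0=s_1\cup s_2$. The cocycle $t\cup s_2-\xi\cup\epsilon_0$ is unramified, so its class is zero. Thus $z$ is cohomologous to $-\xi\cup(\epsilon-\epsilon_0)$.

The restriction of the cocycle $\epsilon-\epsilon_0$ to $I$ is
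$$r(u)=\epsilon|_I\in\mathrm{Hom}(I,W)=\mathrm{End}^0(V).$$
The pairing of an unramified class with a tamely ramified class gives
$$\Phi_\ell(u)=c\cdot\mathrm{tr}\big(\xi(\mathrm{Fr}_\ell^2)\,r(u)\big),\tag{3}$$
where $c\ne0$ does not depend on $u$.

*Step 2: a model.* Put $w=u-i$. Then
$$F=b\,w\,(w^2+b^2\eta)\,\eta',$$
where $\eta$ and $\eta'$ are units at the point $w=0$ of the special fibre of $\mathbb P^1_R$. Blow up the ideal $(w,b)$, and normalize the resulting surface in the function field of $C$.

Above the exceptional line, with coordinate $\omega=w/b$, the reduced equation is a double cover branched at $\infty$ and at the three roots of $\omega(\omega^2+\eta)$. This is a smooth curve $Z_0$ of genus one.

Above the original line, the reduction of $F/b$ is $-a^4u^4(u^2+1)^3$. This gives one component, of multiplicity one, which is smooth above $u=1$.

The two lines cross at the point $ww'=b$, where $w'=b/w$. There $F$ is a unit times $bw^3$. So the normalization has the local equation $\sqrt w\sqrt{w'}=\sqrt b$, and $\sqrt b$ has valuation $e$ in $R$. Resolving this node inserts a chain of smooth rational curves $Z_1,\dots,Z_{e-1}$, joining $Z_0$ to the component above the original line. Call that component $Z_e$.

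Resolve the other singularities in any way, to obtain a regular proper model $\mathcal C$ over $R$. The components $Z_0,\dots,Z_{e-1}$ have multiplicity one and meet only their neighbours in the chain. Hence $Z_0^2=-1$, and $Z_k^2=-2$ for $0<k<e$. A point with $u$ close to $i$ reduces to $Z_0$. A point with $u=1$ reduces to $Z_e$.

*Step 3: the residues.* The maps $\phi_1,\phi_2$ extend to morphisms from $\mathcal C$ to the smooth model of $B$, because $\mathcal C$ is regular and an elliptic curve contains no rational curves. So $s_1\cup s_2$ defines a class in $H^2(\mathcal C,W)$.

The cochain $\epsilon$ trivializes this class on the generic fibre. It therefore lifts the class to cohomology with supports in the special fibre. By purity, that group is the direct sum of one copy of $W(-1)$ for each component $Z$. Write the lift as $(r_Z)$. Then
$$s_1\cup s_2=\sum_Z r_Z\,[Z]\quad\text{in }H^2(\mathcal C,W).\tag{4}$$
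Pulling the lift back along a section that meets $Z$ shows that $r(u)=r_Z$ for that section, up to a fixed sign.

On $Z_0$, the function $x(u)$ reduces to $1/(2ia\omega)$. So $\phi_2$ maps $Z_0$ isomorphically to the reduction of $B$. Since $u$ reduces to $i$, we have $\phi_1=\iota\circ\phi_2$ on $Z_0$. By (2), the restriction of $s_1\cup s_2$ to $Z_0$ is $c'\iota$ with $c'\ne0$. Its restriction to each of the rational curves $Z_1,\dots,Z_{e-1}$ is zero.

Write $r_k=r_{Z_k}$, and restrict (4) to $Z_0,\dots,Z_{e-1}$. We obtain
$$r_1-r_0=c'\iota,\qquad r_{k+1}-2r_k+r_{k-1}=0\quad(0<k<e).$$
Hence $r_e-r_0=ec'\iota$.

Since $\iota$ commutes with Frobenius, $\mathrm{tr}(\xi(\mathrm{Fr}_\ell^2)\iota)=2\,\mathrm{tr}(\xi(\mathrm{Fr}_\ell)\iota)$. By (3), the difference $\Phi_\ell(1)-\Phi_\ell(u)$ is a nonzero multiple of $e\,\mathrm{tr}(\xi(\mathrm{Fr}_\ell)\iota)$. ∎

*Proof of Theorem 4.* Enlarge $S$ to contain $\ell$ and the given primes. By Lemma 5, we can choose $u_\ell$ so that $\sum_{v\in S}\Phi_v(u_v)\ne0$. By weak approximation, infinitely many $u\in\mathbb Q$ are close to $u_v$ for all $v\in S$, and to $u_\infty$ if it is given. Lemma 4 gives the required element of $\text{Ш}(E^{F(u)})$ for each of them.

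For fixed $D$, the curve $Dy^2=F(u)$ has genus 6, so it has finitely many rational points by Faltings's theorem [20]. The values $F(u)$ therefore lie in infinitely many square classes. ∎

### Three and five.

Let $p$ be 3 or 5, and put $V=E[p]$. Let $Y$ be the curve that classifies elliptic curves $B$ together with an isomorphism $B[p]\to V$ preserving the Weil pairing. It is a fine moduli space, and is an open subset of $\mathbb P^1_{\mathbb Q}$ [21]. In particular, it satisfies weak approximation.

The subgroups $\mathcal L_v(B^D)$ are locally constant on $Y(\mathbb Q_v)$. Indeed, points that generate $B^D(\mathbb Q_v)/p$ extend to nearby fibres, and their Kummer classes do not change. The dimension of $\mathcal L_v(B^D)$ is always half that of the ambient cohomology group.

Let $B_0$ be the curve $y^2=x^3+x$, and put $M=\mathbb Q(i,E[p],B_0[p])$. An element $\sigma\in G_M$ acts on $E[p^2]$ as $1+p\alpha$ and on $B_0[p^2]$ as $1+p\beta$, where $\alpha\in\mathrm{End}(V)$ and $\beta\in\mathbb F_p[\iota]$.

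**Lemma 6.** *For some $\sigma\in G_M$, the element $\beta$ is not a scalar.*

*Proof.* By the theory of complex multiplication, $G_{\mathbb Q(i)}$ acts on $B_0[p^2]$ through all of $(\mathbb Z[i]/p^2)^\times$. Modulo scalars, this group has a quotient of order $p$. It defines a cyclic extension $K/\mathbb Q(i)$ of degree $p$, which is Galois over $\mathbb Q$.

If $\beta$ were always a scalar, we would have $K\subset M$. The degree of $\mathbb Q(i,B_0[p])$ is prime to $p$. So a Sylow $p$-subgroup $U$ of $\mathrm{Gal}(M/\mathbb Q)$ would have order $p$, act faithfully on $V$, and map isomorphically to $\mathrm{Gal}(K/\mathbb Q(i))$.

By the Frattini argument, the normalizer of $U$ maps onto $\mathrm{Gal}(\mathbb Q(i,\mu_p)/\mathbb Q)$. Choose $\tau$ in the normalizer that fixes $i$ and has nonsquare determinant on $V$. It acts on $U$ by the ratio of its eigenvalues, which is a nonsquare and so is not 1. But $\tau$ fixes $i$, so it centralizes $\mathrm{Gal}(K/\mathbb Q(i))$. This is a contradiction. ∎

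*Proof of Theorem 1.* Let $N$ be the conductor of $E$, and take $\sigma$ as in Lemma 6. By the Chebotarev theorem, there is a prime $\ell\nmid6pN$ whose Frobenius acts as $\sigma$ on $M(E[p^2],B_0[p^2])$. In particular $\ell\equiv1\pmod4$.

The curve $B_\ell:y^2=x^3+x+\ell$ over $\mathbb Q_\ell$ has the same reduction as $B_0$. The local Galois group acts trivially on $B_\ell[p]$ and on $V$. So every isomorphism $g:B_\ell[p]\to V$ that preserves the Weil pairing gives a point of $Y(\mathbb Q_\ell)$. At that point, the trace in Theorem 4 is
$$\mathrm{tr}(\alpha\,g\iota g^{-1})-\mathrm{tr}(\beta\iota).$$
The second term is nonzero, because $\beta$ is not a scalar. The first term changes sign if we compose $g$ with an element of $\mathrm{SL}_2(\mathbb F_p)$ that conjugates $\iota$ to $-\iota$. Such an element exists, because the determinant maps $\mathbb F_p[\iota]^\times$ onto $\mathbb F_p^\times$. So the trace is nonzero for some $g$.

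Choose a point of $Y(\mathbb Q)$ that is close to $(B_\ell,g)$ at $\ell$, and close to $E$ at infinity and at the primes dividing $6pN$. Let $B$ be the corresponding curve. After rescaling its equation, condition 2 of Theorem 4 holds with $e=1$.

We claim that $u=0$ is admissible at every prime $v$. If $v\mid 6pN$, then $\mathcal L_v(B^D)=\mathcal L_v(E^D)$ for all $D$, by local constancy. Otherwise $B[p]$ is unramified at $v$, so $B$ is semistable at $v$ by Raynaud's criterion [22]. Then Lemma 1 or Lemma 2 applies. Theorem 4 now gives the first statement.

For the second statement, take $u_v=0$ at $v=3,5,\infty$. Since $B$ is close to $E$ at these places, $D$ has the local square class of $-12987\cdot263466$. This is the square class of $-2\cdot481\cdot4879$, which is negative, is 1 modulo 3, and is 2 modulo 5. ∎

### Eleven and seventeen.

Here the partners $B$ are taken from the literature. We use the models with $a=-27c_4$ and $b=-54c_6$.

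*Proof of Theorem 2 for $p=17$.* Take
$$B:\ y^2+xy=x^3+8124402\,x-11887136703 .$$
The isomorphism $E[17]\cong B[17]$ was found by Cremona, and is proved in [23,24]. We have
$$\Delta(E)=-3^5\,5^2\,7^2,\qquad \Delta(B)=-3^2\,5^2\,7^2\,13^{17},\qquad c_6(B)=5\cdot7\cdot11\cdot61\cdot437346011 .$$
At every prime other than 13 and 17, all quadratic twists of both curves have Tamagawa number prime to 17. At 17, both curves have good reduction. So Lemma 1 applies away from 13, and Lemma 2 applies at 13. This verifies condition 1.

The prime $\ell=61$ divides $c_6(B)$ exactly once, and does not divide $c_4(B)$. Counting points gives $a_{61}(E)=-7$ and $a_{61}(B)=10$. So (1) holds, and with it condition 2. ∎

*Proof of Theorem 2 for $p=11$.* Take
$$B:\ y^2+xy+y=x^3-x^2-1755\,x-27349 .$$
The isomorphism $E[11]\cong B[11]$ is due to Fisher [25]. Both curves are semistable, and
$$\Delta(E)=-2\cdot7^7\cdot11\cdot29\cdot263^{11},\qquad \Delta(B)=2^5\cdot7^2\cdot11\cdot29^4,\qquad c_6(B)=3^4\cdot43\cdot61\cdot113 .$$
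Case 1 of Lemma 1 applies away from 11 and 263, and case 3 applies at 11.

The quotient $F(1)/F(0)$ has the square class of $-2\Delta(B)$, which is that of $-11$. This is not a square modulo 263. So for one of $u=0$ and $u=1$, the curve $E^{F(u)}$ does not have split multiplicative reduction at 263. Case 1 of Lemma 1 applies to that value. This verifies condition 1.

Again $\ell=61$ divides $c_6(B)$ exactly once, and does not divide $c_4(B)$. Counting points gives $a_{61}(E)=1$ and $a_{61}(B)=-10$. So (1) holds. ∎

### Density.

We use two results. Smith [13] proved that if an elliptic curve over $\mathbb Q$ has no rational point of order 2, then its quadratic twists of rank at most one have density one. The parity theorem of Dokchitser–Dokchitser [26], with the Cassels–Tate pairing, shows that $\dim\mathrm{Sel}_p(A)$ is odd if $A$ has root number $-1$ and no rational point of order $p$. Viewing Selmer groups as intersections of isotropic subspaces follows Poonen–Rains [27].

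*Proof of Theorem 3.* Fix a prime $\ell\nmid 2pN$ that splits completely in $\mathbb Q(V)$. Then $H^1(\mathbb Q_\ell,V)=V\otimes H$, where $H=\mathrm{Hom}(G_{\mathbb Q_\ell},\mathbb F_p)$ has dimension 2. The Tate pairing is the tensor product of two symplectic forms. Its isotropic planes are therefore the spaces $\Lambda\otimes H$ and $V\otimes\lambda$, for lines $\Lambda\subset V$ and $\lambda\subset H$. The group $\mathcal L_\ell(E)$ is of the second kind.

For each of the $p+1$ lines $\Lambda$, identify the $p$-torsion of the Tate curve with parameter $\ell^p$ with $V$, preserving the Weil pairing and sending $\mu_p$ to $\Lambda$. This is a point of $Y(\mathbb Q_\ell)$ with Kummer image $\Lambda\otimes H$. Choose $E_\Lambda\in Y(\mathbb Q)$ close to this point at $\ell$, and close to $E$ at $p$. By Hilbert irreducibility, we may assume that $E_\Lambda$ has no rational point of order 2.

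Now restrict $D$ as follows. Require that $D$ is a square at $\ell$. At each other prime $v$ dividing $2p$ or one of the conductors, fix a square class for which $H^0(\mathbb Q_v,E^D[p])=0$. This is possible, because at most two of the four or more classes fail. Finally, fix the sign of $D$ so that $E^D$ has root number $-1$. The discriminants that remain have positive density.

For these $D$, the curves $E^D$ and $E_\Lambda^D$ have the same local conditions away from $\ell$. At the chosen primes other than $p$, the local $H^1$ vanishes. At $p$ we use local constancy, and elsewhere we use Lemma 1.

Consider the global classes that satisfy these conditions away from $\ell$. By Poitou–Tate duality, their image $J$ in $V\otimes H$ is an isotropic plane. Let $k$ be the dimension of the kernel of this localization map.

If $J=\Lambda\otimes H$, then $\dim\mathrm{Sel}_p(E_\Lambda^D)=k+2$. If $J=V\otimes\lambda$, then $\dim\mathrm{Sel}_p(E^D)$ is $k$ or $k+2$. So $k$ is odd, and $\dim\mathrm{Sel}_p(E_\Lambda^D)=k+1\ge2$ for every $\Lambda$.

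In either case, some $E_\Lambda^D$ has a Selmer group of dimension at least 2. It has no rational point of order $p$. For all $D$ outside a set of density zero, its rank is at most one, so $\text{Ш}(E^D_\Lambda)[p]\ne0$. One of the $p+1$ curves must therefore account for a set of positive upper density. ∎

## Discussion

Theorems 1 and 2 produce elements of Tate–Shafarevich groups without determining the rank or the $L$-value of any twist. They assume neither the finiteness of $\text{Ш}$ nor any case of the Birch–Swinnerton-Dyer conjecture. For 3 and 5, the result holds for every curve over $\mathbb Q$, whatever the image of Galois.

The results fall short of the expected truth in three ways. First, they do not reach all primes. Theorem 4 needs a partner $B$, and conjecturally no curve has a non-isogenous partner when $p>17$. Second, we do not settle the other families in [1], which belong to the primes 7, 11 and 19. The curve in Theorem 2 for $p=11$ is not the curve of conductor 11 considered there. Third, the twists in Theorems 1 and 2 form a thin set. Theorem 3 gives positive upper density, but only for one curve out of $p+1$, and it does not say which.

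The proof suggests a way to continue. It uses $B$ mainly as a source of two Galois-equivariant maps from the $p$-torsion of a hyperelliptic Jacobian to $E[p]$. Any other source of such maps would open the same route to larger primes.
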